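\documentclass[11pt]{article}
\usepackage{amsfonts,amsmath,amssymb}
\newcommand{\PP}{{\mathbb O}P^2}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\OO}{{\mathbb O}}
\newcommand{\HH}{{\cal H}}
\newcommand{\FF}{{\cal F}}
\newcommand{\tr}{{\rm Tr}\,}
\newcommand{\head}[1]{\vspace{0.35truecm}\noindent{\bf #1}}
\newcommand{\pf}[1]{\vspace{0.25truecm}\noindent{\it #1}}
\newcommand{\qed}{\hfill q.e.d.\vspace{0.25truecm}}
\begin{document}

\title{{\bf Isoparametric hypersurfaces and polar foliations\\
in the Cayley projective plane}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
In this paper, we classify the isoparametric hypersurfaces and the polar
foliations of the Cayley projective plane. Every isoparametric hypersurface
is an open part of a geodesic sphere or of a tube around a totally geodesic
quaternionic projective plane. There are exactly eight non-trivial polar
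foliations up to congruence, and exactly one of them is inhomogeneous.
The Hopf fibration used for the other projective spaces does not exist here.
We replace it by a finite symmetric matrix, whose eigenvalues are the sums of
the families of principal curvatures of the lift to a Hilbert space.
\end{abstract}

\section{Introduction}
A hypersurface of a Riemannian manifold is called {\it isoparametric} if,
locally, it and its sufficiently close parallel hypersurfaces have constant
mean curvature. A singular Riemannian foliation of codimension $r$ is called
{\it polar} if each regular point lies on a {\it section}, that is, on a
complete totally geodesic $r$-dimensional immersed submanifold which meets all
the leaves and always meets them orthogonally. The foliation is called
{\it homogeneous} if its leaves are the orbits of an isometric action, and
{\it trivial} if it has only one leaf or if all its leaves are points.

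In spheres, the classification of these objects goes back to Cartan and
M\"unzner [M]. It was obtained by Thorbergsson [Th] in higher codimension, and
the last case of codimension one was settled by Chi [C].
Dom\'{\i}nguez-V\'azquez [D] and Dom\'{\i}nguez-V\'azquez--Gorodski [DG]
treated complex and quaternionic projective spaces, apart from codimension one
in ${\mathbb C}P^{15}$ and ${\mathbb H}P^7$. They lift the foliation to a
sphere by the Hopf fibration. The Cayley projective plane $\PP$ is the only
compact symmetric space of rank one which is not the base of such a fibration,
and to our knowledge the problem has remained open there in every codimension.
Tang [Ta] studied the possible multiplicities by topological methods, and
Murphy [Mu] studied curvature-adapted hypersurfaces. The homogeneous case was
settled by Iwata, Podest\`a--Thorbergsson and Gorodski--Kollross.

\head{Fact 1 ([I], [PT], [GK]).} {\sl The non-trivial homogeneous polar
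foliations of $\PP$ are given by the following groups.

{\rm (i)} In codimension one: $Spin(9)$ and $Sp(3)\cdot Sp(1)$. Their regular
orbits are the geodesic spheres and the tubes around ${\mathbb H}P^2$,
respectively.

{\rm (ii)} In codimension two: $Spin(8)$, $Spin(2)\cdot Spin(7)$,
$Spin(3)\cdot Spin(6)$, $SO(3)\times G_2$ and $SU(3)\cdot SU(3)$. The last two
groups have no fixed point, and they have a totally geodesic orbit
$\RR P^2$ and ${\mathbb C}P^2$, respectively.}

\vspace{0.35truecm}

Terng--Thorbergsson [TT] showed that submanifolds of any symmetric space of
compact type can be lifted to a Hilbert space through the parallel transport
map. The principal curvatures of the lift are the reciprocals of the focal
radii. Koike used this lift to study the mean curvature flow, and his starting
point is the following fact.

\head{Fact 2 ([K]).} {\sl For an equifocal submanifold, the non-zero principal
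curvatures of the lift form finitely many families, one for each class of
parallel focal hyperplanes. Summing the families by the expansion
$\cot s=\sum_{j\in{\mathbb Z}}(s+j\pi)^{-1}$ expresses the mean curvature
vector in terms of the focal hyperplanes and their multiplicities alone.}

\vspace{0.35truecm}

Similar sums appear in our setting. Let $N$ be any
$d$-dimensional submanifold of $\PP$ and $v$ a unit normal vector. The focal
radii $t_i\in(0,\pi)$ give families $\{(t_i+j\pi)^{-1}\}_{j\in{\mathbb Z}}$,
with sums $\cot t_i$. We show that these sums are the eigenvalues of an
explicit symmetric matrix $\widehat A_v$ of size $d+7$, which contains the
shape operator $A_v$ as a block (Lemma 3.1). Its trace is the mean curvature,
as in Fact 2. The trace of its square and its rank are also determined by the
focal data. We compare them with the $Spin(9)$-structure, and find that
a suitable focal submanifold is totally geodesic. This gives the following
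result.

\head{Theorem A.} {\sl A connected hypersurface of $\PP$ is isoparametric if
and only if it is an open part of one of the following:

{\rm (i)} a geodesic sphere;

{\rm (ii)} a tube around a totally geodesic ${\mathbb H}P^2$.

\noindent
In particular, it is an open part of a homogeneous hypersurface.}

\vspace{0.35truecm}

\noindent
{\it Remark 1.1.} We assume neither completeness, nor constancy of the
principal curvatures, nor curvature-adaptedness. The statement has no analogue
in general complex and quaternionic projective spaces, which can contain
inhomogeneous isoparametric hypersurfaces ([D], [DG]). The numerical
restrictions in Steps 1 and 2 of the proof are in the line of [M], [TT] and
[Ta], and we do not claim them as new. The new point is the determination of
the hypersurface from them.

\vspace{0.35truecm}

Fix $o\in\PP$, and let $\HH:S^{15}\to S^8$ be the octonionic Hopf map on the
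unit sphere of $T_o\PP$. For $k=0,1,2,3$, let $G_k:=SO(k+1)\times SO(8-k)$ act
on $S^8\subset\RR^{k+1}\oplus\RR^{8-k}$. Denote by $\FF_k$ the partition of
$\PP$ into the sets
$$\{\exp_o(tv)\,\vert\,\HH(v)\in O\}\qquad
\left(0\leq t\leq\tfrac{\pi}{2},\ \ O\ \mbox{an orbit of}\ G_k\right).$$

\head{Theorem B.} {\sl Every non-trivial polar foliation of $\PP$ has
codimension one or two, and is congruent to exactly one of the following eight
polar foliations:

{\rm (i)} the orbit foliations of $Spin(9)$ and of $Sp(3)\cdot Sp(1)$;

{\rm (ii)} the foliations $\FF_0,\FF_1,\FF_2$ and $\FF_3$;

{\rm (iii)} the orbit foliations of $SO(3)\times G_2$ and of
$SU(3)\cdot SU(3)$.

\noindent
The foliation $\FF_3$ is inhomogeneous, and the other seven are homogeneous.}

\vspace{0.35truecm}

\noindent
{\it Remark 1.2.} The foliations $\FF_k$ are composed foliations of the kind
considered by Lytchak [L] and Radeschi [R], and $\FF_3$ induces on $S^{15}$ one
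of the inhomogeneous families of [FKM]. Our claim is the completeness of the
list, not the novelty of this example. Lytchak's classification [L] concerns
spaces of higher rank and does not cover $\PP$.

\vspace{0.35truecm}

In the last section, we verify that the $\FF_k$ are polar, decide their
homogeneity, and tabulate the six foliations of codimension two.

\section{Preliminaries}
In this section, we fix the notation and state the known results which we use.

\head{2.1. The Cayley projective plane}
(see [GWZ], [Wo]).
We normalize $\PP=F_4/Spin(9)$ so that its sectional curvature ranges over
$[1,4]$. Its isometry group $F_4$ is compact and simply connected. The group
$H^j(\PP;{\mathbb Z}_2)$ is ${\mathbb Z}_2$ for $j=0,8,16$ and is zero
otherwise.

Each tangent space carries traceless symmetric endomorphisms $I_p$, linear in
$p\in\RR^9$, with $I_p^2=|p|^2{\rm id}$. The Hopf map is defined by
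$\langle\HH(v),p\rangle=\langle I_pv,v\rangle$. It is $Spin(9)$-equivariant and
satisfies $|\HH(v)|=|v|^2$. Up to scale, it is a Riemannian submersion
$S^{15}\to S^8$ with totally geodesic fibres. For a unit vector $p$, the
$(+1)$-eigenspace $L_p$ of $I_p$ has dimension $8$ and is called a {\it line}.
A unit vector $v$ lies in exactly one line, namely $L(v):=L_{\HH(v)}$.
We can identify the tangent space isometrically with $\OO^2$ so that the lines
are
$$\{0\}\times\OO\qquad\mbox{and}\qquad\{(a,ma)\,\vert\,a\in\OO\}\quad(m\in\OO),$$
and any prescribed line can be taken as $\{0\}\times\OO$. The Jacobi operator
$R(\cdot,v)v$ equals $4$ on $V_v:=L(v)\cap v^{\perp}$ and $1$ on
$L(v)^{\perp}$.

\head{2.2. Totally geodesic submanifolds}
(Wolf [Wo]).
The proper complete connected totally geodesic submanifolds of dimension at
least two are the spheres $S^r$ ($2\leq r\leq8$) of curvature $4$, the plane
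$\RR P^2$ of curvature $1$, ${\mathbb C}P^2$ and ${\mathbb H}P^2$. Each is
unique up to congruence. The tangent spaces of $S^r$ lie in lines, and those
of $S^8=\OO P^1$ are lines. The cut locus of a point is an $\OO P^1$, and the
tubes around it are the geodesic spheres centered at that point. Unit vectors
$v$ and $v'\perp L(v)$ span a tangent plane of an $\RR P^2$.

For a subspace $T$ of a tangent space with orthonormal basis $\{e_i\}$, set
$$\tau(T):=\sum_i\HH(e_i)\in\RR^9.$$
This is independent of the basis, and $\tau(T^{\perp})=-\tau(T)$. If
$T\subset L_p$, then $\tau(T)=(\dim T)p$.

\head{2.3. Focal points.}
Let $N$ be a submanifold, $v$ a unit normal vector at $x$, $T:=T_xN$, and
$\gamma_v(t):=\exp(tv)$. By an {\it $N$-Jacobi field} we mean a Jacobi field
$Y\perp\gamma_v'$ with $Y(0)=a$ and $Y'(0)=-A_va+b$, where $a\in T$ and
$b\in T^{\perp}\cap v^{\perp}$. Using parallel translation, define an
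endomorphism of $v^{\perp}$ by $J_v(t)(a+b):=Y(t)$, and set
$\theta_v(t):=\det J_v(t)$. The order of a zero $t\not=0$ of $\theta_v$ is the
multiplicity of the focal point $\gamma_v(t)$. For small $t>0$,
$\theta_v'/\theta_v$ is the Laplacian of the distance from $N$ at
$\gamma_v(t)$.

\head{2.4. Isoparametric functions.}
Let $F$ be a non-constant smooth function on a compact connected Riemannian
manifold with $|\nabla F|^2=h^2(1-F^2)$. By a theorem of Wang [Wa], the sets
$M_{\pm}:=F^{-1}(\pm1)$ are smooth submanifolds and every other level set is a
tube around each of them. Thus $F=\pm\cos(h\,{\rm dist}(\cdot,M_{\pm}))$, and
$F^{-1}(0)$ cuts the manifold into two disc bundles over $M_+$ and $M_-$.

An isoparametric hypersurface of $S^{n+1}$ has $g\in\{1,2,3,4,6\}$ distinct
principal curvatures. Their multiplicities satisfy $2n=g(m_1+m_2)$, with
$m_1=m_2$ if $g$ is odd [M]. For $n=7$, this forces $g\leq2$. Hence the
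isoparametric families of hypersurfaces of $S^8$ are, up to rotation, the orbit
foliations of the groups $G_k$.

\head{2.5. Polar foliations.}
Let $\FF$ be a non-trivial polar foliation of codimension $r$ of $\PP$. Its
leaves are closed, and it has the following properties (see [A], [T\"o], [AT]
and Section 2 of [L]).

\vspace{0.15truecm}

(P1) Let $N$ be the leaf through $x$. Then $\FF$ induces through $\exp_x$ an
isoparametric foliation of the Euclidean space $T^{\perp}_xN$, called the
{\it slice foliation}, which has $\{0\}$ as a leaf. Its sections are the
tangent spaces of the sections of $\FF$ through $x$. In particular, every
normal vector is tangent to a section.

(P2) A regular leaf has flat normal bundle. The end-point map of a local
parallel normal vector field is a submersion onto an open subset of a leaf.

(P3) Let $\widetilde\Sigma$ be the universal cover of a section. The singular
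points in $\widetilde\Sigma$ form a locally finite union of complete totally
geodesic hypersurfaces, called {\it mirrors}. Each mirror has a positive
multiplicity, and the codimension of the leaf through a point is $r$ plus the
sum of the multiplicities of the mirrors through it. The reflection in a mirror
is a {\it leaf-preserving} isometry, that is, it sends each point to a point
over the same leaf. If $y\in\widetilde\Sigma$ and $y'\in\widetilde\Sigma'$ lie
over the same leaf, then some leaf-preserving isometry
$\widetilde\Sigma\to\widetilde\Sigma'$ sends $y$ to $y'$.

\vspace{0.15truecm}

We also use a theorem of Wilking [Wi] (see also [L]). For a singular Riemannian
foliation of positive codimension on a complete positively curved manifold, any
two points are joined by a broken geodesic orthogonal to the leaves.

\section{Proofs of Theorems A and B}
Let $N$ be a submanifold of $\PP$ of dimension $d\leq15$, $v$ a unit normal
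vector at $x$, and $T:=T_xN$. Let $B_v:T\to V_v$ be the orthogonal projection.
Define a symmetric endomorphism of the abstract direct sum $T\oplus V_v$ by
$$\widehat A_v:=\begin{pmatrix}A_v&B_v^{\ast}\\ B_v&0\end{pmatrix}.$$
For a submanifold of a complex or quaternionic projective space, the analogous
matrix is the shape operator of its Hopf lift.

\head{Lemma 3.1.} {\sl We have
$$\theta_v(t)=\sin^{22}t\,\cdot\det(\cot t\,{\rm id}-\widehat A_v).\leqno{(3.1)}$$
Hence the eigenvalues of $\widehat A_v$ are the cotangents of the focal radii
in $(0,\pi)$, with the same multiplicities, and there are $d+7$ of them.
Furthermore,
$$\tr\widehat A_v^2=\tr A_v^2+d+\langle\tau(T),\HH(v)\rangle,\leqno{(3.2)}$$
$${\rm rank}\,\widehat A_v\geq2\left(8-\dim(T^{\perp}\cap L(v))\right).
\leqno{(3.3)}$$}

\pf{Proof.} A Jacobi field orthogonal to $\gamma_v$ is given by
$Y(t)=c(t)Y(0)+s(t)Y'(0)$. Here $(c,s)=(\cos t,\sin t)$ on $L(v)^{\perp}$ and
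$(c,s)=(\cos2t,\frac12\sin2t)$ on $V_v$. Thus
$\det s=\sin^{15}t\cos^7t$ and $s^{-1}c=\cot t-\tan t\cdot\Pi$, where $\Pi$ is
the projection onto $V_v$. The matrix $s^{-1}J_v$ is block triangular and is
the identity on $T^{\perp}\cap v^{\perp}$. With $z=\cot t$, we obtain
$$\theta_v(t)=\sin^{15}t\cos^7t\,\cdot\det\left(z-A_v-z^{-1}B_v^{\ast}B_v\right).$$
Since $\det(z-\widehat A_v)=z^7\det(z-A_v-z^{-1}B_v^{\ast}B_v)$, this is (3.1).

The projection onto $L(v)$ is $\frac12({\rm id}+I_{\HH(v)})$, and $T\perp v$.
Hence $B_v^{\ast}B_v$ is the compression of this projection to $T$, and
$2\tr B_v^{\ast}B_v=d+\langle\tau(T),\HH(v)\rangle$. This gives (3.2).

The kernel of $B_v^{\ast}$ is $T^{\perp}\cap V_v$, so $B_v$ has rank
$u:=8-\dim(T^{\perp}\cap L(v))$. The image of $\widehat A_v$ contains
${\rm Im}\,B_v^{\ast}\oplus\{0\}$, and its projection to $V_v$ is
${\rm Im}\,B_v$. So it has dimension at least $2u$. \qed

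The proof also shows that the coefficients of $\det(z-\widehat A_v)$ are
polynomials in $v$, and that the eigenvalues of $\widehat A_{-v}$ are the
negatives of those of $\widehat A_v$. Next we recognize totally geodesic
submanifolds from these eigenvalues.

\head{Lemma 3.2.} {\sl Let $N$ be connected. In each statement, assume the
hypothesis for all unit normal vectors $v$ at all points of $N$.

{\rm (i)} If $\widehat A_v=0$, then $N$ is a point or an open part of an
$\OO P^1$.

{\rm (ii)} If $2\leq d\leq7$ and $\tr\widehat A_v^2=d$, then $N$ is an open
part of an $\RR P^2$ or of a ${\mathbb C}P^2$.

{\rm (iii)} If $d=8$ and $\widehat A_v$ has the eigenvalues $1,0,-1$ with
multiplicities $4,7,4$, then $N$ is an open part of an ${\mathbb H}P^2$.}

\pf{Proof.} Fix a point of $N$, and write $V:=T^{\perp}$ and $\tau:=\tau(T)$.

(i) The submanifold is totally geodesic. Since $B_v=0$, we have $L(v)\subset V$
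for all $v$. Two distinct lines span the whole tangent space. Hence either $T=0$,
or $V$ and $T$ are lines.

(ii) By (3.2), $\langle I_{\tau}v,v\rangle=-\tr A_v^2\leq0$ on $V$. If
$\tau\not=0$, then $I_{\tau}$ is positive definite on an $8$-dimensional
subspace. That subspace meets $V$ non-trivially because $\dim V\geq9$, which is
a contradiction. Hence $\tau=0$ and $A_v=0$ for all $v$. In the list of 2.2,
the condition $\tau=0$ excludes the spheres.

(iii) By (3.2), $\tr A_v^2=-\langle\tau,\HH(v)\rangle$. So it suffices to show
that $\tau=0$, and then to apply 2.2 again. Suppose that $\tau\not=0$. We claim
that $A_v^2$ is a positive multiple of the identity for every unit $v\in V$.

If $V$ is a line, then $B_v=0$. So $A_v$ has the eigenvalues $\pm1$, each with
multiplicity $4$, and the claim holds.

Assume that $V$ is not a line. By (3.3), every line which meets $V$
non-trivially meets it in dimension at least $4$. There are at least two such
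lines and $\dim V=8$, so this dimension is always exactly $4$. Fix $v$, and
choose coordinates with $L(v)=\{0\}\times\OO$. Write
$V\cap L(v)=\{0\}\times V_2$, and let $V_1\subset\OO$ be the projection of $V$
to the first factor. Both $V_1$ and $V_2$ have dimension $4$. Consider the
affine subspace
$${\cal M}:=\{m\in\OO\,\vert\,(a,ma)\in V\ \mbox{for all}\ a\in V_1\}.$$
If the line of slope $m$ meets $V$ non-trivially, then the intersection
projects onto $V_1$ for dimension reasons, and so $m\in{\cal M}$. Therefore,
for $0\not=a\in V_1$, the similarity $m\mapsto ma$ maps ${\cal M}$ onto
$\{b\,\vert\,(a,b)\in V\}$, which is a coset of $V_2$. Let $m_0$ be the point
of ${\cal M}$ nearest to $0$. Then $m_0a\perp V_2$ for all $a\in V_1$, and we
have the orthogonal decomposition
$$V=(\{0\}\times V_2)\oplus\{(a,m_0a)\,\vert\,a\in V_1\}.$$
If $m_0=0$, then $V$ is the sum of $4$-dimensional subspaces of two orthogonal
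lines $L_p$ and $L_{-p}$, so $\tau=0$. Hence $m_0\not=0$, and $m_0V_1$ is the
orthogonal complement of $V_2$ in $\OO$. The projection of $(0,m_0a)$ to $V$ is
$(1-q)(a,m_0a)$, where $q:=(1+|m_0|^2)^{-1}<1$. It follows that
$B_vB_v^{\ast}=q\,{\rm id}$ on $\{0\}\times m_0V_1$. Thus
$U:={\rm Im}\,B_v^{\ast}$ has dimension $4$, and $B_v^{\ast}B_v=q\,{\rm id}$
on $U$.

The second row of the equation $\widehat A_v^3=\widehat A_v$ reads
$$B_v(A_v^2+B_v^{\ast}B_v)=B_v,\qquad B_vA_vB_v^{\ast}=0.$$
The transpose of the first relation gives $A_v^2=(1-q){\rm id}$ on $U$. The
second gives $A_vU\perp U$. Hence $T=U\oplus A_vU$, and
$A_v^2=(1-q){\rm id}$ on all of $T$. The claim is proved.

By the claim, $A_v^2=Q(v){\rm id}$ for the positive definite quadratic form
$Q(v):=\frac18\tr A_v^2$ on $V$. So the $8$-dimensional space $T$ is a module
over the Clifford algebra of $(V,Q)$. This algebra is the algebra of real
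$16\times16$ matrices, which has no module of dimension $8$. Therefore
$\tau=0$. \qed

The following lemma allows us to use topology although Theorem A is local. It
adapts the argument by iterated Laplacians with which M\"unzner [M] proved that
his functions are polynomials.

\head{Lemma 3.3.} {\sl Let $h,\lambda>0$ and $c\in\RR$. Every germ of a smooth
function on $\PP$ with
$$|\nabla F|^2=h^2(1-F^2),\qquad\Delta F=-\lambda(F+c)$$
is the germ of a real analytic solution defined on all of $\PP$.}

\pf{Proof.} Give $F_4$ the bi-invariant metric for which the projection onto
$\PP$ is a Riemannian submersion. Its fibres are totally geodesic. So the lift
$f$ of $F+c$ satisfies
$$\Delta f=-\lambda f,\qquad|\nabla f|^2=h^2(1-(f-c)^2).\leqno{(3.4)}$$
Any local solution of (3.4) is real analytic and satisfies $|f-c|\leq1$.
Let $\{K_i\}$ be an orthonormal basis of left-invariant vector fields. They
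commute with $\Delta=\sum_iK_i^2$. Set
$$\Phi_j:=\sum_{i_1,\cdots,i_j}(K_{i_1}\cdots K_{i_j}f)^2,\qquad
D:=\tfrac12\Delta+\lambda.$$
Then $\Phi_0=f^2$ and $\Phi_{j+1}=D\Phi_j$. By (3.4), $D$ acts on the
polynomials of degree at most two in $f$ through a fixed $3\times3$ matrix.
Hence $\Phi_j\leq C^{2j+2}$, where $C$ depends only on $h,\lambda,c$. By the
Cauchy--Schwarz inequality, $|Z^jf|\leq C^{j+1}|Z|^j$ for each $Z$ in the
complexified Lie algebra. So the Taylor series
$\sum_j(Z^jf)(g)/j!$ of $Z\mapsto f(g\exp Z)$ defines an entire function.

Thus every germ of a solution of (3.4) extends analytically to the ball whose
radius is the injectivity radius of $F_4$, and the extension is again a
solution. Hence the germ can be continued along every path. Since $F_4$ is
simply connected, $f$ extends to $F_4$. The extension is annihilated by the
left-invariant fields of $Spin(9)$, because the germ is. So it descends to
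$\PP$. \qed

\pf{Proof of Theorem A.} The hypersurfaces in (i) and (ii) are principal orbits
of actions of cohomogeneity one, so they are isoparametric. Conversely, let $M$
be a connected isoparametric hypersurface. We first work on a small open part
of $M$ with a unit normal field $v$.

{\it Step 1.} By 2.3, $\theta:=\theta_{v_x}$ is independent of $x\in M$ for
small $t$, and hence for all $t$. By (3.1),
$$\theta(t)={\rm const}\cdot\prod_{i=1}^{22}\sin(t-t_i)\qquad(0<t_i<\pi).$$
Let $t_0$ be a zero of order $m$, so that $1\leq m\leq15$. The map
$x\mapsto\gamma_{v_x}(t_0)$ has constant rank $15-m$, and locally its image is a
submanifold $N$. The map $x\mapsto\gamma_{v_x}'(t_0)$ from $M$ to the unit
normal bundle of $N$ has the injective differential
$Y\mapsto(Y(t_0),Y'(t_0))$. Both manifolds have dimension $15$, so the map is
open. The $M$-Jacobi fields along $\gamma_{v_x}$ are therefore the $N$-Jacobi
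fields, up to the shift of the parameter.

By Lemma 3.1 for $N$, the polynomial $\det(z-\widehat A_w)$ is independent of
$w$ on an open subset of some unit normal sphere $S^m$ of $N$. By analyticity,
it is independent of $w$ on the whole sphere. Comparing $w$ with $-w$, we see
that the zeros of $\theta$, with their orders, are symmetric about $t_0$.

Since $t_0$ was an arbitrary zero, the zeros form an arithmetic progression and
their orders alternate. Shift $t$ so that the zeros are $j\pi/h$
($j\in{\mathbb Z}$) and $M$ lies between $0$ and $\pi/h$. Here $h$ is a positive
integer. Let $m_1$ be the order for even $j$ and $m_2$ the order for odd $j$.
Counting the zeros in a period, we have
$$h(m_1+m_2)=44.\leqno{(3.5)}$$
We expand $\theta'/\theta=\sum_i\cot(t-t_i)$ in partial fractions and sum the
even and the odd family separately, as in Fact 2. Regarding $t$ as a function
near $M$, we obtain
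$$\Delta t=\frac{\theta'}{\theta}
=\frac h2\left(m_1\cot\frac{ht}2-m_2\tan\frac{ht}2\right).\leqno{(3.6)}$$
Hence $F:=\cos ht$ satisfies
$$|\nabla F|^2=h^2(1-F^2),\qquad
\Delta F=-\frac{h^2}2\bigl((m_1+m_2+2)F+m_1-m_2\bigr).\leqno{(3.7)}$$
By Lemma 3.3, $F$ extends to $\PP$. The hypersurface $M$ has constant mean
curvature, so it is real analytic. Since it is connected, all of $M$ lies in
one regular level set of $F$.

{\it Step 2.} Let $M_{\pm}$ be as in 2.4, and set $M_0:=F^{-1}(0)$. On
$M_{\pm}$ we have $\Delta F=\mp h^2\,{\rm codim}\,M_{\pm}$. So (3.7) shows that
$M_+$ and $M_-$ have codimension $m_1+1$ and $m_2+1$, respectively. The
complement of one of them is therefore connected. It retracts onto the other,
so both are connected.

Suppose that neither $m_1$ nor $m_2$ belongs to $\{7,15\}$. The top
Stiefel--Whitney class of the normal bundle of $M_{\pm}$ is the restriction of
the Poincar\'e dual of $M_{\pm}$, so it vanishes by 2.1. By the Gysin sequence,
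the total ${\mathbb Z}_2$-Betti number of $M_0$ is twice that of $M_+$, and
also twice that of $M_-$. Hence $\chi(M_+)\equiv\chi(M_-)$ modulo $2$. On the
other hand, $M_0$ has odd dimension, so
$$3=\chi(\PP)=\chi(M_+)+\chi(M_-).$$
This is a contradiction. Replacing $F$ by $-F$ if necessary, we may assume that
$m_1\in\{7,15\}$. By (3.5), either $h=2$, or $(h,m_1,m_2)=(4,7,4)$.

{\it Step 3.} By (3.7), formula (3.6) holds for the distance $t$ from $M_+$ on
the whole region $0<t<\pi/h$. So it determines $\theta_w$ for every unit normal
vector $w$ of $M_+$. By Lemma 3.1, the eigenvalues of $\widehat A_w$ are
$\cot(j\pi/h)$ for $0<j<h$, with multiplicity $m_2$ for odd $j$ and $m_1$ for
even $j$.

If $h=2$, then $\widehat A_w=0$. By Lemma 3.2 (i), $M_+$ is a point or an
$\OO P^1$, and the regular level sets are geodesic spheres. If $h=4$, then
$\dim M_+=8$ and the eigenvalues are $1,0,-1$ with multiplicities $4,7,4$. By
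Lemma 3.2 (iii), $M_+$ is an ${\mathbb H}P^2$, and the regular level sets are
the tubes around it. \qed

Next we turn to Theorem B. Let $\FF$ be a non-trivial polar foliation of
codimension $r$. We need two lemmas. The first is the usual count of focal
points for a polar foliation (compare [T\"o]).

\head{Lemma 3.4.} {\sl Let $N$ be a leaf and $v$ a unit normal vector tangent
to a section $\Sigma$. Assume that $\gamma_v$ contains a regular point. Then the
multiplicity of $\gamma_v(t)$ as a focal point of $N$ is the sum of the
multiplicities of the mirrors through $\gamma_v(t)$, plus its multiplicity as a
conjugate point of $\gamma_v(0)$ in $\Sigma$.}

\pf{Proof.} Extend the velocity at a regular point of $\gamma_v$ to a parallel
normal field along the leaf of that point. The geodesics with these initial
velocities give a $(16-r)$-dimensional space ${\cal W}$ of Jacobi fields along
$\gamma_v$. By (P2), these geodesics meet $N$ at time $0$, and they do so
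orthogonally. Also by (P2), $\{Y(t)\,\vert\,Y\in{\cal W}\}$ is the tangent
space of the leaf through $\gamma_v(t)$. So ${\cal W}$ consists of $N$-Jacobi
fields normal to $\Sigma$. By (P3), the dimension of
$\{Y\in{\cal W}\,\vert\,Y(t)=0\}$ is the sum of the multiplicities of the
mirrors through $\gamma_v(t)$.

The Jacobi fields of $\Sigma$ which are orthogonal to $\gamma_v$ and vanish at
$0$ form an $(r-1)$-dimensional space of $N$-Jacobi fields tangent to $\Sigma$.
The two spaces together give all $N$-Jacobi fields, and the statement follows.
\qed

\head{Lemma 3.5.} {\sl If $r\geq2$, then $r=2$ and the sections are totally
geodesic planes $\RR P^2$.}

\pf{Proof.} By (P3), all sections have the same type in the list of 2.2. In
particular $r\leq8$. By Lemma 3.1, a regular leaf has $23-r$ focal points in
$(0,\pi)$ along a normal geodesic. At most $r-1$ of them come from conjugate
points in the section. By Lemma 3.4, there is at least one mirror. Since
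${\mathbb C}P^2$ and ${\mathbb H}P^2$ have no totally geodesic hypersurface,
they are not sections.

Suppose that the sections are spheres $S^r$. We claim that the normal space
$T^{\perp}_xN$ of every leaf $N$ lies in a line. This is clear if $x$ is
regular. Otherwise, the unit sphere of $T^{\perp}_xN$ has dimension at least
two, and the slice foliation has codimension $r-1\geq1$ in it. By Wilking's
theorem, any two of its points are joined by a chain of arcs of great circles
orthogonal to the leaves. By (P1), each arc is contained in the tangent space
of a section, and hence in a line. Consecutive arcs have a common unit vector,
so they lie in the same line. This proves the claim.

Take a point $x$, and let $S$ be the $\OO P^1$ through $x$ whose tangent space
contains the normal space of the leaf at $x$. A geodesic which starts at $x$
orthogonally to the leaf stays in $S$. At any later point $y$, its velocity is
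normal to the leaf and tangent to $S$. By the claim, the whole normal space at
$y$ is then tangent to $S$. Thus every broken geodesic from $x$ orthogonal to
the leaves stays in $S$. This contradicts Wilking's theorem for $\FF$. \qed

\pf{Proof of Theorem B.} Let $r=1$. By (P2), the focal radii of a regular leaf
and their multiplicities are locally constant along it. By (3.1) and 2.3, the
leaf is isoparametric. By Theorem A, it is a geodesic sphere or a tube around
${\mathbb H}P^2$. The other leaves are its parallel and focal submanifolds, so
$\FF$ is as in (i).

Let $r\geq2$. By Lemma 3.5, the universal cover of a section is the unit sphere
$S^2\subset\RR^3$. The mirrors are great circles $n^{\perp}$, with
multiplicities $m_n$. The reflections in them generate a finite group $W$, which
preserves the mirrors and their multiplicities. Take $e\in S^2$, and let $N$ be
the leaf over which it lies. For a unit vector $v\perp e$, the geodesic
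$\cos t\cdot e+\sin t\cdot v$ meets a mirror $n^{\perp}\not\ni e$ exactly once
in $(0,\pi)$, and it has no conjugate point there. Lemmas 3.1 and 3.4 give
$$\det(z-\widehat A_v)=\prod_{\langle n,e\rangle\not=0}
\left(z+\frac{\langle n,v\rangle}{\langle n,e\rangle}\right)^{m_n},
\leqno{(3.8)}$$
where the product runs over the mirrors not containing $e$. This holds first
for $v$ not tangent to a mirror, and then for all $v$ by continuity. For regular
$e$, comparison of the degrees gives
$$\sum_nm_n=21.\leqno{(3.9)}$$

Call two unit normal vectors of $N$ {\it equivalent} if a leaf-preserving
isometry between the universal covers of two sections carries one to the other.
By (P1) and (P3), every unit normal vector of $N$ is equivalent to a vector
$v\perp e$ as above. Equivalent vectors have the same polynomial (3.8). By
(P3), the leaf through $\exp(tv)$ is the set of points $\exp(tv')$ with $v'$
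equivalent to $v$. Every point of $\PP$ lies on a normal geodesic of $N$.
Therefore {\it $\FF$ is determined by $N$ and this equivalence relation}.

{\it Case 1: $W$ acts reducibly on $\RR^3$.} We can choose $e$ so that each
mirror either contains $e$ or equals $e^{\perp}$. By (3.8), $\widehat A_v=0$
for all unit normal vectors of $N$. The normal spaces of $\OO P^1$ are lines,
which contain no plane of curvature $1$. So Lemma 3.2 (i) shows that $N$ is a
point, and we may assume that $N=\{o\}$. The equivalence classes are then the
leaves of the slice foliation on $S^{15}\subset T_o\PP$, which is an
isoparametric family of hypersurfaces.

Let $v$ be a point of a regular leaf of this family, and $v'$ the unit normal
there. Then $v$ and $v'$ span a tangent plane of a section, which has curvature
$1$. Hence $v'\perp L(v)$. So the regular leaves are unions of fibres of $\HH$,
and so are their focal sets. Since the fibres are totally geodesic, the family
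is the inverse image of an isoparametric family of hypersurfaces of $S^8$. By
2.4, and since $Spin(9)$ acts on $S^8$ as $SO(9)$, the foliation $\FF$ is
congruent to some $\FF_k$.

{\it Case 2: $W$ acts irreducibly.} Then $W$ has type $A_3$, $B_3$ or $H_3$.
The groups $A_3$ and $H_3$ act transitively on their $6$ and $15$ mirrors, so
(3.9) excludes them. Thus the mirrors are $x_i=0$, with a common multiplicity
$a$, and $x_i=\pm x_j$, with a common multiplicity $b$. By (3.9), $a+2b=7$.
Take $e=(1,0,0)$ and $v=(0,\cos\varphi,\sin\varphi)$. Then (3.8) becomes
$$\det(z-\widehat A_v)=z^a(z^2-\cos^2\varphi)^b(z^2-\sin^2\varphi)^b.
\leqno{(3.10)}$$
The degree gives $d=a+4b-7=2b\leq6$, and the roots give
$\tr\widehat A_v^2=2b=d$. By Lemma 3.2 (ii), either $b=1$ and $N=\RR P^2$, or
$b=2$ and $N={\mathbb C}P^2$.

The polynomial (3.10) determines $v$ up to the stabilizer of $e$ in $W$. Hence
two unit normal vectors $v,v'$ of $N$ are equivalent if and only if
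$\widehat A_v$ and $\widehat A_{v'}$ have the same eigenvalues. This condition
involves only the submanifold $N$, which is unique up to congruence. So there
is at most one congruence class of foliations for each value of $b$.

By (P3), the dimensions of the leaves are $2,8,9,11,13,14$ for $b=1$, and
$4,8,9,11,12,14$ for $b=2$. The actions of $SO(3)\times G_2$ and
$SU(3)\cdot SU(3)$ in Fact 1 have no fixed point, so they belong to Case 2.
They have an orbit of dimension $2$ and $4$, respectively. Hence they realize
$b=1$ and $b=2$.

The foliations in (i) are distinguished by the existence of a point leaf, and
so are those in (ii) from those in (iii). The remaining statements concern the
$\FF_k$ and are proved in Proposition 4.1. \qed

\section{The polar foliations of codimension two}
In this section, we study the foliations $\FF_k$ and list the data of all six
foliations of codimension two.

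\head{Proposition 4.1.} {\sl The partitions $\FF_0,\cdots,\FF_3$ are mutually
non-congruent polar foliations of codimension two. The foliation $\FF_k$ is
homogeneous if and only if $k\leq2$.}

\pf{Proof.} Define $w:\PP\to\RR^9$ by $w(\exp_otv):=\sin^2t\cdot\HH(v)$, where
$|v|=1$ and $0\leq t\leq\frac\pi2$. This map is smooth and
$Spin(9)$-equivariant. Its fibres are the point $o$, the points of the cut
locus of $o$, and spheres of dimension $7$. The leaves of $\FF_k$ are the
inverse images of the $G_k$-orbits in the unit ball.

For a plane $P\subset\RR^9$, the subgroup $Spin(7)$ which fixes $P$ acts on each
line $L_p$ ($p\in P$) by the spin representation. So it is transitive on each
fibre of $w$ over $P$. Hence any two fibres are orbits of one group of
isometries, and they are equidistant. The inverse image $\widetilde G_k$ of
$G_k$ in $Spin(9)$ permutes the fibres isometrically, so the leaves of $\FF_k$
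are equidistant too. For $K\in\mathfrak{so}(9)$, set
$$K_w:=(|w|^2-ww^{\top})\,K\,(|w|^2-ww^{\top}).$$
For $w\not=0$, these elements fill out the Lie algebra of the stabilizer of
$w$. Thus the smooth vector fields $y\mapsto K_{w(y)}\cdot y$, together with the
Killing fields of $\widetilde G_k$, span the tangent spaces of the leaves.
Hence $\FF_k$ is a singular Riemannian foliation. Its regular leaves have
dimension $14$.

Take unit vectors $p'\in\RR^{k+1}$, $p''\in\RR^{8-k}$ and $v\in L_{p'}$, and set
$v':=I_{p''}v$. Then $v'\perp L(v)$, so $v$ and $v'$ span the tangent plane at
$o$ of a totally geodesic $\Sigma=\RR P^2$. We have
$$\HH(\cos s\cdot v+\sin s\cdot v')=\cos2s\cdot p'+\sin2s\cdot p''.$$
So $w(\Sigma)$ is the unit disc in $P:={\rm Span}\{p',p''\}$, and $\Sigma$
meets every leaf. By the transitivity of $Spin(7)$, every point lies on such a
$\Sigma$. The tangential part along $\Sigma$ of the Killing field of
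$K\in\mathfrak{so}(9)$ is a Killing field of $\Sigma$ vanishing at $o$. It is
therefore zero if $\langle Kv,v'\rangle=0$. By the equivariance of $\HH$,
$$2\langle Kv,v'\rangle=\langle Kp',p''\rangle.$$
The right side vanishes if $K$ belongs to the Lie algebra of $G_k$, and also if
$K$ annihilates a non-zero vector of $P$. Hence $\Sigma$ meets the leaves
orthogonally, and $\FF_k$ is polar.

The foliation $\FF_0$ has three point leaves. For $k\geq1$, the only point leaf
is $o$, and the least dimension of the other leaves is $k$. So the $\FF_k$ are
mutually non-congruent.

The stabilizer of $P$ in $\widetilde G_k$ has identity component
$Spin(k)\cdot Spin(7-k)\subset Spin(7)$. For $k=0,1,2$, this group is
$Spin(7)$, $SU(4)$ and $U(1)\cdot Sp(2)$, respectively, and it is transitive on
$S^7$. So $\FF_k$ is the orbit foliation of $\widetilde G_k$. Suppose that
$\FF_3$ is the orbit foliation of a connected group. This group fixes $o$ and
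preserves each $G_3$-orbit, so it lies in $\widetilde G_3$. Then the stabilizer
of a generic $p\in P$ is transitive on the unit sphere of $L_p$, and so is its
identity component $Spin(3)\cdot Spin(4)$. But the spin representation of
$Spin(7)$ splits under this group into two $4$-dimensional subspaces. This is a
contradiction. \qed

The Coxeter groups and the multiplicities are given in Table 1. For $\FF_k$,
they are read off from the dimensions of the leaves over the two axes and over
the boundary circle of the disc $w(\Sigma)$. Taking the trace in (3.8), we see
that the mean curvature vector of the regular leaves is the gradient of
$$\rho(e):=-\sum_nm_n\log|\langle n,e\rangle|\qquad(e\in S^2).$$
This is the analogue, for curved sections, of the convex function in [K].

$$\begin{tabular}{|c|c|c|c|c|}
\hline
foliation & group & $W$ & multiplicities & least leaf\\
\hline
$\FF_0$ & $Spin(8)$ & $A_1\times A_1\times A_1$ & $7,7,7$ & point\\
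\hline
$\FF_1$ & $Spin(2)\cdot Spin(7)$ & $A_1\times B_2$ & $7;\,1,6$ & point\\
\hline
$\FF_2$ & $Spin(3)\cdot Spin(6)$ & $A_1\times B_2$ & $7;\,2,5$ & point\\
\hline
$\FF_3$ & none & $A_1\times B_2$ & $7;\,3,4$ & point\\
\hline
Case 2, $b=1$ & $SO(3)\times G_2$ & $B_3$ & $(a,b)=(5,1)$ & $\RR P^2$\\
\hline
Case 2, $b=2$ & $SU(3)\cdot SU(3)$ & $B_3$ & $(a,b)=(3,2)$ & ${\mathbb C}P^2$\\
\hline
\end{tabular}$$

\centerline{{\bf Table 1.}}

\vspace{0.8truecm}

\centerline{{\bf References}}

\vspace{0.3truecm}

{\small\parindent=0pt\parskip=3pt

[A] M. M. Alexandrino, Singular Riemannian foliations with sections,
Illinois J. Math. {\bf 48} (2004) 1163--1182.

[AT] M. M. Alexandrino and D. T\"oben, Singular Riemannian foliations on simply
connected spaces, Differential Geom. Appl. {\bf 24} (2006) 383--397.

[C] Q.-S. Chi, Isoparametric hypersurfaces with four principal curvatures, IV,
J. Differential Geom. {\bf 115} (2020) 225--301.

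[D] M. Dom\'{\i}nguez-V\'azquez, Isoparametric foliations on complex projective
spaces, Trans. Amer. Math. Soc. {\bf 368} (2016) 1211--1249.

[DG] M. Dom\'{\i}nguez-V\'azquez and C. Gorodski, Polar foliations on
quaternionic projective spaces, Tohoku Math. J. {\bf 70} (2018) 353--375.

[FKM] D. Ferus, H. Karcher and H. F. M\"unzner, Cliffordalgebren und neue
isoparametrische Hyperfl\"achen, Math. Z. {\bf 177} (1981) 479--502.

[GK] C. Gorodski and A. Kollross, Some remarks on polar actions,
Ann. Global Anal. Geom. {\bf 49} (2016) 43--58.

[GWZ] H. Gluck, F. Warner and W. Ziller, The geometry of the Hopf fibrations,
Enseign. Math. {\bf 32} (1986) 173--198.

[I] K. Iwata, Compact transformation groups on rational cohomology Cayley
projective planes, Tohoku Math. J. {\bf 33} (1981) 429--442.

[K] N. Koike, Collapse of the mean curvature flow for equifocal submanifolds,
Asian J. Math. {\bf 15} (2011) 101--128.

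[L] A. Lytchak, Polar foliations of symmetric spaces,
Geom. Funct. Anal. {\bf 24} (2014) 1298--1315.

[M] H. F. M\"unzner, Isoparametrische Hyperfl\"achen in Sph\"aren I, II,
Math. Ann. {\bf 251} (1980) 57--71, {\bf 256} (1981) 215--232.

[Mu] T. Murphy, Curvature-adapted submanifolds of symmetric spaces,
Indiana Univ. Math. J. {\bf 61} (2012) 831--847.

[PT] F. Podest\`a and G. Thorbergsson, Polar actions on rank-one symmetric
spaces, J. Differential Geom. {\bf 53} (1999) 131--175.

[R] M. Radeschi, Clifford algebras and new singular Riemannian foliations in
spheres, Geom. Funct. Anal. {\bf 24} (2014) 1660--1682.

[Ta] Z. Z. Tang, Multiplicities of equifocal hypersurfaces in symmetric spaces,
Asian J. Math. {\bf 2} (1998) 181--214.

[Th] G. Thorbergsson, Isoparametric foliations and their buildings,
Ann. of Math. {\bf 133} (1991) 429--446.

[T\"o] D. T\"oben, Parallel focal structure and singular Riemannian foliations,
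Trans. Amer. Math. Soc. {\bf 358} (2006) 1677--1704.

[TT] C. L. Terng and G. Thorbergsson, Submanifold geometry in symmetric spaces,
J. Differential Geom. {\bf 42} (1995) 665--718.

[Wa] Q. M. Wang, Isoparametric functions on Riemannian manifolds I,
Math. Ann. {\bf 277} (1987) 639--646.

[Wi] B. Wilking, A duality theorem for Riemannian foliations in nonnegative
sectional curvature, Geom. Funct. Anal. {\bf 17} (2007) 1297--1320.

[Wo] J. A. Wolf, Elliptic spaces in Grassmann manifolds,
Illinois J. Math. {\bf 7} (1963) 447--462.

}

\end{document}
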